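\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,stmaryrd,enumitem,geometry}
\setenumerate{label={\rm(\alph*)}}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{openproblem}[theorem]{Open Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbf M}
\newcommand{\BB}{\mathbf B}
\newcommand{\CC}{\mathbf C}
\newcommand{\GG}{\mathbf G}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Lin}{Lin}

\begin{document}
\title[The sub-Riemannian Plateau problem]{Partial regularity for the sub-Riemannian Plateau problem in arbitrary corank}
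\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a smooth distribution of any corank on a Riemannian manifold. We show that an integral $k$-current which minimizes mass among currents tangent to $H$ is a smooth submanifold on an open dense subset of its support, provided that its tangent planes are regular in the sense of Gromov. This hypothesis cannot be omitted, and it is automatic in quaternionic contact manifolds. The proof rests on solving the nonlinear tangency constraint without loss of derivatives, which also yields a local isoperimetric inequality for horizontal cycles.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a Riemannian manifold, $H\subset TM$ a smooth distribution of corank $p\geq1$, and $k\geq2$. This paper concerns the area functional
\begin{equation}\label{eq:problem}
\M_g(T)\qquad\text{for locally integral $k$-currents $T$ with }\vec T\in\Lambda_kH\quad\|T\|\text{-a.e.}
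\end{equation}
Such currents are called \emph{horizontal}. We say that $T$ is a \emph{local minimizer} if every point outside $\spt\partial T$ has a relatively compact neighborhood $O$ such that
\begin{equation}\label{eq:min}
\M_g(T\res O)\leq\M_g(T\res O+X)
\end{equation}
for all horizontal integral $k$-cycles $X$ with compact support in $O$.

We prove the following partial regularity theorem.

\begin{bigthm}\label{thm:A}
Let $T$ be a local minimizer of \eqref{eq:problem} whose tangent plane satisfies condition \eqref{eq:R} below at $\|T\|$-almost every point outside $\spt\partial T$. Then $\spt T\setminus\spt\partial T$ has a relatively open and dense subset $\mathcal U$ consisting of smooth points. If the multiplicity of $T$ is constant, then $\mathcal U$ has full $\|T\|$-measure in $\spt T\setminus\spt\partial T$. If $(M,g,H)$ is real analytic, then so is $\mathcal U$.
\end{bigthm}

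A point is \emph{smooth} if near it $T$ is an integer multiple of an oriented embedded $C^\infty$ submanifold. To state the hypothesis, write locally $H=\ker\theta$ for an $\R^p$-valued one-form $\theta$, and put $\omega=d\theta$. A $k$-plane $P\subset H_q$ is \emph{isotropic} if $\omega_q|_P=0$. Almost every tangent plane of a horizontal current outside $\spt\partial T$ is isotropic. Following Gromov \cite{Gro86,Gro96}, an isotropic plane $P$ is called \emph{regular} if
\begin{equation}\tag{R}\label{eq:R}
H_q\ni\nu\longmapsto\omega_q(\nu,\cdot)|_P\in\Lin(P,\R^p)\quad\text{is onto.}
\end{equation}
Neither notion depends on the choice of $\theta$; see \cite{Pan16} for an exposition. We assume no compatibility between $g$ and $H$, and no local model for $H$.

In the basic geometries of corank three the hypothesis always holds.

\begin{corollary}\label{cor:qc}
Let $(M,H)$ be a quaternionic contact manifold of dimension $4n+3$, let $g$ be any Riemannian metric, and let $2\leq k\leq n$. Then the conclusions of Theorem~\ref{thm:A} hold for every local minimizer. In the quaternionic Heisenberg group with a left-invariant metric, every compactly supported horizontal integral $(k-1)$-cycle bounds a horizontal current of least mass, and every such current is real analytic on an open dense subset of its interior support.
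\end{corollary}

Theorem~\ref{thm:A} follows from a pointwise statement, valid for every distribution. We call $q_0$ a \emph{flat point} of $T$, with plane $P_0$ and multiplicity $Q\geq1$, if in normal coordinates at $q_0$ some sequence of blow-ups of $T$ converges to $Q\llbracket P_0\rrbracket$ and the mass measures converge to $Q\mathcal H^k\res P_0$.

\begin{bigthm}\label{thm:B}
Let $T$ be a local minimizer of \eqref{eq:problem}, and let $q_0\notin\spt\partial T$ be a flat point of multiplicity $Q$ whose plane is isotropic and regular. If $T$ has multiplicity at least $Q$ almost everywhere near $q_0$, then $q_0$ is a smooth point. For real analytic data, $\spt T$ is real analytic near $q_0$.
\end{bigthm}

Without the constraint, results of this form go back to De Giorgi and Almgren \cite{Alm68,SS82}. Constrained minimizers among maps of two-dimensional domains were studied by Schoen and Wolfson \cite{SW01} in the Lagrangian case and by Qiu \cite{Qiu03} in the isotropic case. The closest earlier work is that of Orriols \cite{Orr24}, who proved smoothness on an open dense set for Legendrian currents, that is, for $k=n$ in contact manifolds of dimension $2n+1$. In higher corank, variational formulas are available for smooth regular submanifolds \cite{CGR21}, but we know of no regularity theorem for minimizers with $k\geq2$. Three obstacles appear there:
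\begin{enumerate}
\item\label{d:a} there is no Darboux chart, and horizontal graphs are not generated by a potential;
\item\label{d:b} the known method for solving the constraint loses derivatives;
\item\label{d:c} no monotonicity formula is available to bound the density from below.
\end{enumerate}

Regarding \ref{d:a}, a Legendrian graph is the $1$-jet of a function, so two such graphs can be joined by cutting off that function. For general $H$ the equation $u^*\theta=0$ is a nonlinear system. Moreover $H$ typically has no compactly supported symmetries, so ambient flows give no competitors.

Gromov solves this system under \eqref{eq:R} by inverting its linearization algebraically and applying Nash's implicit function theorem. This requires many derivatives, whereas the graphs which approximate a current are only Lipschitz. To overcome \ref{d:b} we use that the error $\beta=u^*\theta$ and its differential $d\beta=u^*\omega$ are equally regular. Hence $\beta=d\zeta+\eta$ with both $\zeta$ and $\eta$ one derivative better than $\beta$, and \eqref{eq:R} allows us to cancel the two terms separately. Carried out on a Whitney decomposition, this corrects almost horizontal graphs with simultaneous Lipschitz and $W^{1,2}$ bounds, and leaves them unchanged on a prescribed compact set (Proposition~\ref{prop:correct}).

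As in \cite{Alm68,Orr24}, we address \ref{d:c} with an isoperimetric inequality. The same correction procedure produces one from a single regular plane.

\begin{bigthm}\label{thm:C}
Suppose that $H_{q_0}$ contains a regular isotropic $k$-plane. There are $r_1,C>0$ with the following property. If $S$ is a horizontal integral $(k-1)$-cycle supported within distance $r_1$ of $q_0$ and $\M_g(S)\leq r_1^{k-1}$, then $S=\partial R$ for a horizontal integral current $R$ with
\[
\M_g(R)\leq C\,\M_g(S)^{\frac k{k-1}},\qquad \dist(q,\spt S)\leq C\,\M_g(S)^{\frac1{k-1}}\quad\text{for }q\in\spt R.
\]
\end{bigthm}

The link between \eqref{eq:R} and filling inequalities is due to Gromov \cite{Gro96}. Such inequalities were proved for classes of Carnot groups by Young \cite{You13} and Gruber \cite{Gru19}, and for Lipschitz connected spaces of finite Nagata dimension by Basso, Wenger and Young \cite{BWY23}. We use the multiscale approximation of \cite{You13,BWY23}; the additional ingredient is a direct construction of the horizontal simplices.

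The lower bound on the multiplicity in Theorem~\ref{thm:B} is essential to our argument, and we do not resolve the following question.

\begin{openproblem}
In Theorem~\ref{thm:A}, do the smooth points have full measure when the multiplicity is not constant?
\end{openproblem}

\subsection*{Further technical remarks}

Theorem~\ref{thm:A} is false without \eqref{eq:R}, even for bracket generating $H$. On $\R^3\times\R^{k-1}$ take $\theta=dx_3-x_2\,dx_1$. Every isotropic $k$-plane contains $\{0\}\times\R^{k-1}$. By the homotopy formula, a horizontal $k$-cycle is then invariant under translations in these directions, so it vanishes if it has compact support. Thus every horizontal current is a local minimizer. This includes $\gamma\times\R^{k-1}$, where $\gamma(s)=(s,w(s),\int_0^sw)$ and $w$ is Lipschitz but not $C^1$ on any interval. That current has no smooth point.

On a compact manifold, the property that all isotropic $k$-planes are regular is stable under $C^1$-small perturbations of $H$. The first assertion of Corollary~\ref{cor:qc} therefore persists for all nearby distributions. The property also holds for contact structures, so the case $p=1$ contains the Legendrian theorem of \cite{Orr24} and the dimensions $k<n$ left open there.

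The outline of Section~\ref{sec:partial} (density and height bounds, Lipschitz approximation, comparison with a linear problem) is classical \cite{Alm68,SS82,DS14} and is also the one followed in \cite{Orr24}. Splittings $\beta=d\zeta+\eta$ are familiar from the theory of Maxwell's equations \cite{BS87}. The idea of avoiding Nash's theorem by exploiting the structure of the nonlinearity goes back to G\"unther's work on isometric embeddings \cite{Gun89}.

\subsection*{Organization of the paper}

Section~\ref{sec:prel} fixes the local setting. In Section~\ref{sec:graphs} we construct horizontal graphs and prove Theorem~\ref{thm:C}. Section~\ref{sec:partial} establishes $C^{1,1/2}$ regularity, and Section~\ref{sec:higher} upgrades it and completes the proofs of the main results.

\section{Preliminaries}\label{sec:prel}

\subsection{Notation}

We fix a regular isotropic plane $P_0\subset H_{q_0}$ and use normal coordinates in which $q_0=0\in\R^N$ and $P_0=\R^k\times\{0\}$. All constructions take place near $0$, so we may extend $\theta$ and $g$ to $\R^N$ with bounded derivatives. Let $V=P_0^\perp$, let $\pi\colon\R^N\to\R^k$ and $h\colon\R^N\to V$ be the projections, and let $\iota\colon\R^k\to\R^N$ be the inclusion. Open balls in $\R^N$ and $\R^k$ are written $\BB_r(q)$ and $B_r(x)$, and $\CC_r(x)=\pi^{-1}(B_r(x))$. The center is omitted when it is $0$. Constants $c,C>0$ may depend on $\theta,g,k$ and, from Section~\ref{sec:partial} on, on $Q$ and the neighborhood in \eqref{eq:min}.

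We use the theory of currents as in \cite{Sim83}. Unless a subscript is shown, $\M$, $\|T\|$ and $\vec T$ refer to the Euclidean metric. We write $d^T\Phi$ for the differential of $\Phi$ along the tangent planes of $T$, and $\vec P$ for the unit $k$-vector of an oriented plane $P$. A \emph{graph} over $D\subset\R^k$ is a Lipschitz map $u\colon D\to\R^N$ with $\pi\circ u=\mathrm{id}$, and $\GG_u=u_\#\llbracket D\rrbracket$. It is \emph{horizontal} if $u^*\theta=0$ a.e., in which case also $u^*\omega=0$ a.e.

If $T$ is horizontal and $\gamma$ is a test form supported away from $\spt\partial T$, then $T(\omega\wedge\gamma)=T(d(\theta\wedge\gamma))+T(\theta\wedge d\gamma)=0$. This is why almost all interior tangent planes are isotropic.

\subsection{The horizontality constraint}

Since $P_0$ is isotropic at $0$, all $q,a,b\in\R^N$ satisfy
\begin{equation}\label{eq:small}
|\theta_q(a)|\leq C(|ha|+|q||a|),\qquad|\omega_q(a,b)|\leq C(|ha||b|+|a||hb|+|q||a||b|).
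\end{equation}
For $\nu\in V$ let $y(\nu)=\omega_0(\nu,\iota\,\cdot)$. By \eqref{eq:R}, $y$ maps $V_0=V\cap H_0$ onto $\Lin(\R^k,\R^p)$. Therefore
\[
L\colon V\to\R^p\times\Lin(\R^k,\R^p),\qquad L\nu=(\theta_0(\nu),y(\nu)),
\]
has a linear right inverse $L^\dagger$. The model for the linearized constraint is
\[
\LL\phi=d(\theta_0(\phi))+y(\phi),\qquad\text{which satisfies}\qquad\LL\big(L^\dagger(\zeta,\eta)\big)=d\zeta+\eta.
\]

For points $q,q'$ and Lipschitz maps $u,u'$ put $u_t=u+t(u'-u)$ and
\[
\Theta(q,q')=\int_0^1\theta_{q+t(q'-q)}(q'-q)\,dt,\qquad\Gamma(u,u')=\int_0^1\omega_{u_t}(u'-u,Du_t\,\cdot)\,dt.
\]
The formulas of Cartan and Stokes give
\begin{gather}
u'^*\theta-u^*\theta=d\big(\Theta(u,u')\big)+\Gamma(u,u'),\label{eq:cartan}\\
\Theta(q,q')+\Theta(q',q'')-\Theta(q,q'')=\int_{[q,q',q'']}\omega.\label{eq:stokes}
\end{gather}
Taking $u$ constant in \eqref{eq:cartan}, we find
\begin{equation}\label{eq:dTheta}
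d_{q'}\Theta(q,q')(a)=-\int_0^1t\,\omega_{q+t(q'-q)}(q'-q,a)\,dt\qquad\text{for }a\in H_{q'}.
\end{equation}

Two points $q,q'\in\BB_\lambda$ are \emph{$(\lambda,\rho)$-close} if
\[
|q-q'|\leq\rho,\qquad|h(q-q')|\leq\lambda\rho,\qquad|\Theta(q,q')|\leq\lambda\rho^2.
\]
By \eqref{eq:small} and \eqref{eq:stokes}, two points that are $(\lambda,\rho)$-close to a third are $(C\lambda,2\rho)$-close to each other. A compact set $G\subset\BB_\lambda$ is \emph{$\lambda$-flat} if
\[
|h(q-q')|\leq\lambda|\pi(q-q')|,\qquad|\Theta(q,q')|\leq\lambda|\pi(q-q')|^2\qquad\text{for }q,q'\in G.
\]

\subsection{Results from the literature}\label{sec:cited}

We use the following three facts.

\emph{Poincar\'e operator} \cite[Section 3]{CM10}. Let $D$ be open and convex with $B_{1/4}\subset D\subset B_8$. There is a linear operator taking closed two-forms $\gamma$ on $D$ to one-forms $\eta$ with $d\eta=\gamma$, which is bounded from $L^2$ to $W^{1,2}$ and from $C^{0,1/2}$ to $C^{1,1/2}$. The bounds are uniform in $D$, because it is the restriction of a single pseudodifferential operator of order $-1$.

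\emph{Deformation theorem} (Federer and Fleming; see \cite[Appendix]{BWY23}). Let $\Sigma$ be a finite complex of standard simplices, and let $W$ be an integral current in $\Sigma$ whose boundary is a simplicial chain. Then $W=W'+\partial Y$, where $W'$ is an integral simplicial chain, $Y$ is an integral current in $\Sigma$, and $\M(W')+\M(Y)\leq C(\M(W)+\M(\partial W))$. Here $C$ depends only on $\dim\Sigma$.

\emph{Elliptic regularity} \cite[Chapter 6]{Mor66}. A $W^{1,2}$ solution of a linear second order system in divergence form, with $C^{0,1/2}$ coefficients and data, is locally $C^{1,1/2}$ if the Legendre--Hadamard condition holds. A $C^{1,1/2}$ weak solution of a smooth nonlinear system in divergence form is smooth if the linearization along it satisfies that condition. It is analytic if the system is analytic.

\section{Horizontal graphs and fillings}\label{sec:graphs}

\subsection{The linearized constraint}

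Let $\Omega\subset\R^k$ be an open ball of radius at most $1$, let $K\subset\overline\Omega$ be compact and nonempty, and let $\ell>0$ not exceed the radius of $\Omega$. Put $U=\Omega\setminus K$ and $\delta(x)=\frac1{100}\min\{\ell,\dist(x,K)\}$. Choose a maximal disjoint family of balls $B_{\delta_i/8}(c_i)$ with $c_i\in U$ and $\delta_i=\delta(c_i)$. Then the balls $B_{\delta_i/2}(c_i)$ cover $U$. The \emph{cells} of $(\Omega,K,\ell)$ and their enlargements are
\[
D_i=\Omega\cap B_{\delta_i}(c_i),\qquad D_i^*=\Omega\cap B_{4\delta_i}(c_i).
\]
They are convex subsets of $U$ containing a ball of radius $\delta_i/4$. Write $j\sim i$ if $|c_j-c_i|\leq10\delta_i$. Related cells have comparable size, and each index is related to boundedly many others. If $D_j$ meets $D_i$, then $D_i\subset D_j^*\subset\bigcup_{l\sim i}B_{\delta_l/2}(c_l)$. Let $(\chi_i)$ be a smooth partition of unity on $U$ subordinate to the cells, with $|D^m\chi_i|\leq C_m\delta_i^{-m}$.

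We use the scaled norms
\[
|\beta|_i=\sup_{D_i}|\beta|+\delta_i^{1/2}[\beta]_{C^{0,1/2}(D_i)},\qquad\|\phi\|_i=\delta_i^{-1}|\phi|_i+|D\phi|_i.
\]
If $\sup_i\|\phi\|_i<\infty$, then $\phi$ extends to a Lipschitz map on $\overline\Omega$ that vanishes on $K$, with $\Lip\phi\leq C\sup_i\|\phi\|_i$. For a one-form $\beta$ and a locally Lipschitz function $\zeta$ on $U$, both $\R^p$-valued, define
\[
[\beta,\zeta]_i=|\beta|_i+|d\beta|_i+\delta_i^{-1}\fint_{D_i}\big(|\zeta|+|\beta-d\zeta|\big).
\]
Thus $\zeta$ serves as an approximate primitive of $\beta$. The constants below do not depend on $(\Omega,K,\ell)$.

\begin{lemma}\label{lem:linear}
There is a linear map $\mathcal R$, defined on pairs with $[\beta,\zeta]_i<\infty$ for all $i$, such that $\phi=\mathcal R(\beta,\zeta)\colon U\to V$ satisfies
\[
\LL\phi=\beta,\qquad\|\phi\|_i\leq C\sum_{j\sim i}[\beta,\zeta]_j.
\]
The estimate also holds if $|\cdot|_i$ is replaced throughout by $(\fint_{D_i}|\cdot|^2)^{1/2}$.
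\end{lemma}

\begin{proof}
The argument is the same for both norms. On $D_j^*$, let $\eta_j$ be the rescaled Poincar\'e operator applied to $d\beta$. Define $\zeta_j$ by $d\zeta_j=\beta-\eta_j$ and $\int_{D_j^*}(\zeta_j-\zeta)=0$.

Let $n_i=\sum_{l\sim i}[\beta,\zeta]_l$, and suppose that $D_j$ meets $D_i$. Then $\|\eta_j\|_i+\|\zeta_j\|_i\leq Cn_i$, and the same bounds hold on $D_j^*$. Since $d(\zeta_j-\zeta)=(\beta-d\zeta)-\eta_j$, Poincar\'e's inequality gives
\[
\fint_{D_j^*}|\zeta_j-\zeta|\leq C\delta_i^2n_i.
\]
So $\zeta_j-\zeta_i$ has mean at most $C\delta_i^2n_i$ in absolute value on $D_i$, and its differential is $\eta_i-\eta_j$. Hence $\|\zeta_j-\zeta_i\|_i\leq C\delta_in_i$. Put $\bar\zeta=\sum_j\chi_j\zeta_j$ and $\bar\eta=\beta-d\bar\zeta$. On $D_i$ we have
\[
\bar\eta=\sum_j\chi_j\eta_j-\sum_j(\zeta_j-\zeta_i)\,d\chi_j,
\]
so $\|\bar\zeta\|_i+\|\bar\eta\|_i\leq Cn_i$. Take $\phi=L^\dagger(\bar\zeta,\bar\eta)$.
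\end{proof}

\subsection{A nonlinear solvability result}

\begin{proposition}\label{prop:correct}
There is $\lambda_0>0$ with the following property. Let $u\colon U\to\BB_{\lambda_0}$ be a graph and let $\zeta$ be locally Lipschitz. Suppose that
\[
|Du-\iota|_i\leq\lambda_0\quad\text{and}\quad e_i:=[u^*\theta,\zeta]_i\leq\lambda_0\qquad\text{for all }i.
\]
Then there is $\phi\colon U\to V$ such that $(u+\phi)^*\theta=0$ in $U$ and
\[
\sup_i\|\phi\|_i\leq C\sup_ie_i,\qquad\sum_i\delta_i^k\|\phi\|_i^2\leq C\sum_i\delta_i^ke_i^2.
\]
\end{proposition}

\begin{proof}
As $U\subset B_{\lambda_0}$, we have $\delta_i+|u|_i\leq C\lambda_0$. Define $\mathcal N(\phi)=(\beta_\phi,\zeta_\phi)$ by
\[
\beta_\phi=(u+\phi)^*\theta-u^*\theta-\LL\phi,\qquad\zeta_\phi=\Theta(u,u+\phi)-\theta_0(\phi).
\]
Then $\mathcal N(0)=0$, and by \eqref{eq:cartan}
\[
d\beta_\phi=(u+\phi)^*\omega-u^*\omega-d(y(\phi)),\qquad\beta_\phi-d\zeta_\phi=\Gamma(u,u+\phi)-y(\phi).
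\]
Here $d(y(\phi))=\omega_0(D\phi\,\cdot,\iota\,\cdot)+\omega_0(\iota\,\cdot,D\phi\,\cdot)$. All four expressions are thus smooth functions of $(u,Du,\phi,D\phi)$. The derivatives of $\beta_\phi$ and $d\beta_\phi$ with respect to $D\phi$ vanish at $(0,\iota,0,0)$. Their derivatives with respect to $\phi$ are bounded, and $|\phi|_i\leq\delta_i\|\phi\|_i$. The other two expressions have the form $b(u,Du,\phi,D\phi)\phi$ with $b(0,\iota,0,0)=0$. Consequently, if $\|\phi\|_i,\|\phi'\|_i\leq t\leq1$, then
\begin{equation}\label{eq:contract}
[\mathcal N(\phi)-\mathcal N(\phi')]_i\leq C(\lambda_0+t)\|\phi-\phi'\|_i.
\end{equation}
For a large constant $C_1$ and small $\lambda_0$, the map $\phi\mapsto-\mathcal R\big((u^*\theta,\zeta)+\mathcal N(\phi)\big)$ is therefore a contraction of $\{\sup_i\|\phi\|_i\leq C_1\sup_ie_i\}$. Its fixed point satisfies $\LL\phi=-u^*\theta-\beta_\phi$, that is, $(u+\phi)^*\theta=0$. It also satisfies
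\[
\|\phi\|_i\leq C\sum_{j\sim i}\big(e_j+\lambda_0\|\phi\|_j\big).
\]
Square this, multiply by $\delta_i^k$, and sum. Since $\sum_i\delta_i^k<\infty$, the last term can be absorbed.
\end{proof}

The first consequence is an extension theorem. In Heisenberg groups, such a result is due to Di Donato and F\"assler \cite{DF22}.

\begin{proposition}\label{prop:extend}
There is $\lambda_1>0$ such that, for $\lambda\leq\lambda_1$, every nonempty $\lambda$-flat set $G$ is contained in the image of a horizontal graph over $\overline B_\lambda$, and this image is $C\lambda$-flat.
\end{proposition}

\begin{proof}
Use the cells of $(B_\lambda,K,\lambda)$ with $K=\pi(G)$. Choose $q_i\in G$ with $\pi q_i$ nearest to $c_i$, so that $|\pi q_i-c_i|\leq200\delta_i$. Let $u=(\pi|_G)^{-1}$ on $K$, and on $U$ put
\[
u(x)=\iota x+\sum_j\chi_j(x)\,hq_j,\qquad\zeta=\sum_j\chi_j\,\Theta(q_j,u).
\]
This is Whitney's extension, so $\Lip(hu)+|u|_i+|Du-\iota|_i\leq C\lambda$. It follows that $|u^*\theta|_i+|u^*\omega|_i\leq C\lambda$.

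If $D_j$ meets $D_i$, then on $D_i$ we have $|u-q_j|\leq C\delta_i$ and $|h(u-q_j)|\leq C\lambda\delta_i$. By \eqref{eq:small}, \eqref{eq:stokes} and flatness,
\[
|\Theta(q_j,u)|+|\Gamma(q_j,u)|\leq C\lambda\delta_i,\qquad|\Theta(q_j,u)-\Theta(q_i,u)|\leq C\lambda\delta_i^2.
\]
Moreover \eqref{eq:cartan} gives
\[
u^*\theta-d\zeta=\sum_j\chi_j\Gamma(q_j,u)-\sum_j\big(\Theta(q_j,u)-\Theta(q_i,u)\big)d\chi_j.
\]
Hence $e_i\leq C\lambda$. Let $\phi$ be given by Proposition~\ref{prop:correct}, and set $\tilde u=u+\phi$. This graph is horizontal on $U$. It is also horizontal at each density point of $K$ where it is differentiable, because $|\Theta(\tilde u(x),\tilde u(x'))|\leq\lambda|x-x'|^2$ for $x,x'\in K$.

Finally, $\sup|\tilde u|+\Lip(h\tilde u)\leq C\lambda$. By \eqref{eq:dTheta} and \eqref{eq:small}, the gradient of $x'\mapsto\Theta(\tilde u(x),\tilde u(x'))$ is at most $C\lambda|x-x'|$ a.e. So the image of $\tilde u$ is $C\lambda$-flat.
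\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}

We may work with Euclidean mass. Let $\mu=\M(S)>0$ and $\rho_j=2^{-j}C_0\mu^{1/(k-1)}$ for $j\geq0$. We fix the large constants $C_0$ and $\Lambda$ below, and then take $r_1$ small.

\emph{Step 1: simplicial approximations.} By \eqref{eq:stokes}, the function $\varrho(q,q')=|q-q'|+|\Theta(q,q')|^{1/2}$ is a quasi-metric. For $q$ near $0$, the map $q'\mapsto(\mathrm{pr}_{H_0}(q'-q),\Theta(q,q'))$ is a uniformly bi-Lipschitz chart near $0$. Hence small $\varrho$-balls of radius $\rho$ have volume comparable to $\rho^{N+p}$.

Let $Z_j$ be a maximal $\rho_j$-separated subset of $(\spt S,\varrho)$; we regard these sets as disjoint. Fix a smooth $\chi\geq0$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For $z\in Z_j$ put
\[
f_z(q)=\chi\big(|q-z|/\rho_j\big)\,\chi\big(|\Theta(z,q)|/\rho_j^2\big).
\]
Then $\sum_{z\in Z_j}f_z\geq1$ on $\spt S$. By \eqref{eq:dTheta}, the derivative of $f_z$ along $H$ is at most $C/\rho_j$.

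Let $\Sigma_j$ be the nerve of $\{\spt f_z\}_{z\in Z_j}$, and let $\Sigma_j'$ be the nerve for $Z_j\cup Z_{j+1}$. By the volume estimate, the vertices of $\Sigma=\bigcup_j\Sigma_j'$ have bounded degree. The map $\psi_j=(f_z/\sum_{w\in Z_j}f_w)_{z\in Z_j}$ sends $\spt S$ into $\Sigma_j$, and the linear homotopy from $\psi_j$ to $\psi_{j+1}$ stays in $\Sigma_j'$. It sweeps out a current $W_j$ with $\partial W_j=\psi_{j+1\#}S-\psi_{j\#}S$. As $S$ is horizontal,
\[
\M(\psi_{j\#}S)+\M(W_j)\leq C\mu\rho_j^{1-k}.
\]
The deformation theorem gives $\psi_{j\#}S=S_j+\partial Y_j$ in $\Sigma_j$, with $S_j$ simplicial. Applying it again to $W_j+Y_j-Y_{j+1}$ gives a simplicial $k$-chain $R_j$ in $\Sigma_j'$, and
\begin{equation}\label{eq:chains}
\partial R_j=S_{j+1}-S_j,\qquad\M(S_j)+\M(Y_j)+\M(R_j)\leq C\mu\rho_j^{1-k}.
\end{equation}
This constant does not depend on $C_0$. We fix $C_0$ so large that \eqref{eq:chains} forces $S_0=0$.

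\emph{Step 2: horizontal simplices.} Color the vertices of $\Sigma$ with boundedly many colors so that adjacent vertices differ. Assign generic points $\xi_c\in B_1$ to the colors, so that any $k+1$ or fewer of the points $\xi_c,\xi_c/2$ with distinct colors are affinely independent. Put $\lambda=\Lambda^{-1}+r_1+\Lambda\rho_0$. Move each $z\in Z_j$, of color $c$, to
\[
z'=z+\Lambda\rho_j\,\iota\xi_c+\nu,\qquad\text{where }\nu\in V,\quad|\nu|\leq C\lambda\Lambda\rho_j,\quad\Theta(z,z')=0.
\]
Such a $\nu$ exists by \eqref{eq:small} and the inverse function theorem, since $\theta_0|_V$ is onto.

Let $\sigma$ be a simplex of $\Sigma_j'$ of dimension at most $k$, and let $\sigma'\subset\R^k$ be the convex hull of the points $\pi z'$, where $z$ ranges over its vertices. For large $\Lambda$, the simplex $\sigma'$ is uniformly nondegenerate, with edges of length comparable to $\Lambda\rho_j$. For vertices $z,w$ of $\sigma$, each of the pairs $(z',z)$, $(z,w)$, $(w,w')$ is $(C\lambda,C\Lambda\rho_j)$-close. So the moved vertices form a $C\lambda$-flat set, with $C$ independent of $\Lambda$.

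By induction on $\dim\sigma$, we construct horizontal graphs over the simplices $\sigma'$ which have $C\lambda$-flat images and extend those over the faces. By Proposition~\ref{prop:extend}, it suffices to check that the union of the images over the facets is $C\lambda$-flat. For edges this was just shown. In higher dimensions, let $x,x'$ lie in two facets of $\sigma'$. By nondegeneracy there is $x''$ in their common face with $|x-x''|+|x''-x'|\leq C|x-x'|$. The points above $x$ and $x'$ are both $(C\lambda,C|x-x'|)$-close to the point above $x''$, which gives the claim. There are only $k$ induction steps, so all flatness constants stay below $\lambda_1$ if $\Lambda$ is large and $r_1$ is small.

Composing with the affine maps $\sigma\to\sigma'$, we obtain a map $\Phi$ on the $k$-skeleton of $\Sigma$. On simplices of $\Sigma_j'$ it is horizontal and $C\rho_j$-Lipschitz, and it moves vertices by at most $C\rho_j$.

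\emph{Step 3: summation.} By \eqref{eq:chains}, $\M(\Phi_\#R_j)\leq C\mu\rho_j$. Thus $R=\sum_j\Phi_\#R_j$ is horizontal and integer rectifiable. It has mass at most $C\mu\rho_0$, lies within $C\rho_0$ of $\spt S$, and satisfies $\partial R=\lim_j\Phi_\#S_j$.

To identify the limit, let $\Phi'$ be affine on simplices with $\Phi'(z)=z$. The homotopy formula and \eqref{eq:chains} show that $\Phi_\#S_j$, $\Phi'_\#S_j$ and $(\Phi'\circ\psi_j)_\#S$ are at flat distance at most $C\mu\rho_j$ from each other. The map $\Phi'\circ\psi_j$ moves points of $\spt S$ by at most $C\rho_j$ and has bounded derivative along $H$. So the last current is at flat distance at most $C\mu\rho_j$ from $S$. Hence $\partial R=S$.\qed

\section{Partial regularity}\label{sec:partial}

In this section $T_*$ is a local minimizer which, near $0$, has no boundary and has multiplicity at least $Q$ a.e. We shrink $r_1$ so that $\overline\BB_{r_1}$ and the fillings from Theorem~\ref{thm:C} lie in such a neighborhood, in which \eqref{eq:min} also holds. By \eqref{eq:min}, a restriction of $T_*$ has no more $g$-mass than any horizontal current in this neighborhood with the same boundary.

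A \emph{sheet over $B_r(x)$} is a restriction $T$ of $T_*$ to an open subset of $\CC_r(x)\cap\BB_{r_1}$ such that $\partial T$ vanishes in $\CC_r(x)$ and $\pi_\#T=Q\llbracket B_r(x)\rrbracket$. Its restrictions to smaller cylinders are again sheets. For oriented $k$-planes $P$, the \emph{excess} is
\[
E(x,r;P)=r^{-k}\int_{\CC_r(x)}|\vec T-\vec P|^2\,d\|T\|,\qquad E(x,r)=\min_PE(x,r;P).
\]
We call $T$ an \emph{$\eps$-sheet} if $\spt T\subset\BB_\eps$ and $E(x,r;P_0)\leq\eps$. The goal of this section is the following statement.

\begin{theorem}\label{thm:epsreg}
There is $\eps_*>0$ such that every $\eps_*$-sheet over $B_R$ coincides in $\CC_{R/32}$ with $Q\GG_f$, where $f$ is a horizontal graph of class $C^{1,1/2}_{\mathrm{loc}}$.
\end{theorem}

We first record some elementary bounds. The signed Jacobian of $\pi$ on $T$ is $J=1-\frac12|\vec T-\vec P_0|^2$. If $|\vec P-\vec P_0|\leq\frac14$, then $1\leq2J+C|\vec T-\vec P|^2$. For such $P$ and Borel sets $Z\subset B_r(x)$ it follows that
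\begin{gather}
Q|Z|\leq\|T\|(\pi^{-1}Z)\leq2Q|Z|+C\int_{\pi^{-1}Z}|\vec T-\vec P|^2\,d\|T\|,\label{eq:mass}\\
E(x,r;P_0)\leq C\big(E(x,r;P)+|\vec P-\vec P_0|^2\big).\label{eq:tilt1}
\end{gather}
For arbitrary planes, the lower bound in \eqref{eq:mass} gives
\begin{equation}\label{eq:tilt2}
|\vec P-\vec P'|^2\leq C\big(E(x,r;P)+E(x,r;P')\big).
\end{equation}

\subsection{Density and height bounds}

\begin{lemma}\label{lem:density}
Let $T$ be the restriction of $T_*$ to an open subset of $\BB_{r_1}$. Let $\Phi\geq0$ be Lipschitz, vanish at some point of $\spt T$, and satisfy $|d^T\Phi|\leq1$. If $\rho\leq1$ and $\Phi\geq\rho$ on $\spt\partial T$, then $\|T\|(\{\Phi<\rho\})\geq c\rho^k$.
\end{lemma}

\begin{proof}
Let $a(s)=\|T\|(\{\Phi<s\})$, which is positive for $s>0$. For a.e.\ $s<\rho$, the slice $\partial(T\res\{\Phi<s\})$ is a horizontal integral cycle of mass at most $a'(s)$. Theorem~\ref{thm:C} and minimality give $a'(s)\geq c\min\{1,a(s)^{(k-1)/k}\}$, and we integrate.
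\end{proof}

\begin{lemma}\label{lem:height}
For every $\gamma\in(0,1)$ there is $\eps>0$ such that each $\eps$-sheet $T$ over $B_r(x)$ satisfies
\[
|h(q-q')|\leq\gamma r,\qquad|\Theta(q,q')|\leq\gamma r^2\qquad\text{for }q,q'\in\spt T\cap\CC_{r/4}(x).
\]
\end{lemma}

\begin{proof}
Write $B=B_r(x)$ and $E_0=E(x,r;P_0)$. We claim that if a smooth function $\Phi$ satisfies
\begin{equation}\label{eq:osc}
|d^T\Phi|\leq1,\qquad r^{-k}\int|d^T\Phi|\,d\|T\|+E_0\leq c_0\gamma^{k+1}
\end{equation}
with $c_0$ small, then its oscillation on $\spt T\cap\CC_{r/2}(x)$ is at most $\gamma r$.

Suppose that $\Phi(q')-\Phi(q)>\gamma r$ for two such points. Let $\Psi$ be the truncation of $(\Phi-\Phi(q))/(\gamma r)$ to $[0,1]$. Apply Lemma~\ref{lem:density} with $\rho=\gamma r/8$ to $\frac12(|\Phi-\Phi(q)|+|\cdot-q|)$, and likewise at $q'$. It shows that $\{\Psi\leq\frac14\}$ and $\{\Psi\geq\frac34\}$ both have mass at least $c\gamma^kr^k$. Thus
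\begin{equation}\label{eq:osclow}
\int|\Psi-\kappa|\,d\|T\|\geq c\gamma^kr^k\qquad\text{for every }\kappa\in\R.
\end{equation}

Let $T_\xi$ be the slice of $T$ by $\pi$ at $\xi\in B$. For a.e.\ $\xi$ it is a finite sum of atoms whose weights add up to $Q$ and are at least $Q$ in absolute value. Let $X$ be the set of $\xi$ for which there is exactly one atom. Outside $X$ we have $\M(T_\xi)\geq2Q$. Since $\M(T)-Q|B|=\frac12E_0r^k$, the area formula gives
\[
\int_{B\setminus X}\M(T_\xi)\,d\xi+\int(1-|J|)\,d\|T\|\leq CE_0r^k.
\]
Let $F(\xi)=T_\xi(\Psi)/Q$. Testing $\partial T=0$ with $\Psi\,\pi^*\alpha$, for $(k-1)$-forms $\alpha$ compactly supported in $B$, shows that $F\in BV(B)$ and $|DF|(B)\leq C\int|d^T\Psi|\,d\|T\|$. On $X$, the number $F(\xi)$ is the value of $\Psi$ at the atom. Let $\kappa\in[0,1]$ be nearest to the mean of $F$. By the area formula and Poincar\'e's inequality,
\[
\int|\Psi-\kappa|\,d\|T\|\leq Q\int_X|F-\kappa|+CE_0r^k\leq Cr|DF|(B)+CE_0r^k\leq Cc_0\gamma^kr^k.
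\]
This contradicts \eqref{eq:osclow} and proves the claim.

As $|d^Th|\leq C|\vec T-\vec P_0|$, the claim applies to the components of $h$. So the oscillation of $h$ on $\spt T\cap\CC_{r/2}(x)$ is at most $\gamma_1r$, where $\gamma_1\to0$ as $\eps\to0$. For $q$ in this set, \eqref{eq:dTheta} and \eqref{eq:small} give
\[
|d^T\Theta(q,\cdot)|\leq Cr\big(\gamma_1+\eps+|\vec T-\vec P_0|\big)\qquad\text{in }\CC_{r/2}(x).
\]
Now apply the claim to the sheet over $B_{r/2}(x)$ and to the components of $\Theta(q,\cdot)/(Cr)$.
\end{proof}

\subsection{Lipschitz approximation}

\begin{lemma}\label{lem:lip}
For every $\lambda\in(0,1)$ there are $\eps,C_\lambda>0$ with the following property. If $T$ is an $\eps$-sheet over $B_{40r}(x)$, then there are a horizontal graph $u$ over $\overline B_{2r}(x)$ with $\Lip(hu)\leq\lambda$ and a nonempty compact set $K\subset\overline B_{2r}(x)$ such that $u(K)\subset\spt T$, the currents $T$ and $Q\GG_u$ agree on $\pi^{-1}K$, and
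\[
|B_{2r}(x)\setminus K|+\|T\|\big(\CC_{2r}(x)\setminus\pi^{-1}K\big)\leq C_\lambda E(x,40r)\,r^k.
\]
\end{lemma}

\begin{proof}
Let $P$ attain $E(x,40r)$. By \eqref{eq:tilt2}, $|\vec P-\vec P_0|^2\leq C\eps$. For a small $\eps'>0$ put
\[
K=\{x'\in\overline B_{2r}(x):E(x',\rho;P)\leq\eps'\text{ for all }\rho\leq32r\}.
\]
This set is compact. The weak type bound for the maximal function gives $|B_{2r}(x)\setminus K|\leq CE(x,40r)r^k/\eps'$, so $K\neq\emptyset$ if $\eps\ll\eps'$. The mass bound then follows from \eqref{eq:mass}.

By \eqref{eq:tilt1}, $T$ restricts to a $C(\eps+\eps')$-sheet over each ball appearing in the definition of $K$. Let $G=\spt T\cap\pi^{-1}K$, so that $\pi(G)=K$. For $q,q'\in G$, apply Lemma~\ref{lem:height} with center $\pi q$ and radius $8|\pi(q-q')|$, or with radii tending to $0$ if $\pi q=\pi q'$. It shows that $G$ is $64\gamma$-flat, for any prescribed $\gamma$, once $\eps$ and $\eps'$ are small. Proposition~\ref{prop:extend} now gives $u$. The rectifiable current $T\res\pi^{-1}K$ is carried by the image of $u$, so it equals $u_\#\pi_\#(T\res\pi^{-1}K)=Qu_\#\llbracket K\rrbracket$.
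\end{proof}

\subsection{Construction of competitors}\label{sec:comp}

Consider numbers $r_n,\eps_n\to0$ with $r_n/\eps_n\to0$, points $b_n\to0$, and linear maps $A_n\to\iota$ with $\pi A_n=\mathrm{id}$ whose images are isotropic at $b_n$. Let $u_n\colon B_{2r_n}(x_n)\to\BB_{Cr_n}(b_n)$ be horizontal graphs, written as
\begin{equation}\label{eq:blowup}
u_n(x_n+r_n\xi)=a_n+r_nA_n\xi+r_n\eps_nv_n(\xi),\qquad v_n\colon B_2\to V,\quad\int_{B_2}v_n=0.
\end{equation}
Assume that $v_n\rightharpoonup v$ in $W^{1,2}(B_2)$ and that $|Dv_n|^2d\xi$ converges weakly to a measure $\mu$ on $B_2$. We call $\varphi\in C_c^\infty(B_s,V_0)$ \emph{admissible} if $y(\varphi)=d\psi$ for some $\psi\in C_c^\infty(B_s,\R^p)$.

\begin{lemma}\label{lem:comp}
There is $\lambda_2\in(0,1)$ such that the following holds whenever $\Lip(hu_n)\leq\lambda_2$.
\begin{enumerate}
\item The limit satisfies $\theta_0(v)=0$ and $d(y(v))=0$.
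\item Let $s\in(1,2)$ satisfy $\mu(\partial B_s)=0$, and let $\varphi$ be admissible. For large $n$ there are uniformly Lipschitz horizontal graphs $\tilde u_n$ over $\overline B_{sr_n}(x_n)$, with the same boundary values as $u_n$, such that
\[
\eps_n^{-1}\big(D\tilde u_n(x_n+r_n\,\cdot)-A_n\big)\to D(v+\varphi)\qquad\text{strongly in }L^2(B_s).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
On $\BB_{Cr_n}(b_n)$, the forms $\theta$ and $\omega$ are $O(r_n)$ on the image of $A_n$. Divide the equations $u_n^*\theta=0$ and $u_n^*\omega=0$ by $\eps_n$. The term quadratic in $Dv_n$ is $O(\eps_n)$ in $L^1$, so in the limit $\theta_0(Dv)=0$ and $d(y(v))=0$. Since $v$ has mean zero, this proves (a).

For (b), fix $\ell$ so small that $\varphi$ and $\psi$ vanish on $Z_\ell=\overline B_s\setminus B_{s-3\ell}$. We use the cells of $(B_s,\partial B_s,\ell)$ and their images under $\xi\mapsto x_n+r_n\xi$. With an even mollifier $\kappa_\delta$ supported in $B_\delta$, put
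\[
\bar v_n=\sum_j\chi_j\,(v_n*\kappa_{\delta_j}),\qquad m_i=\fint_{B_{10\delta_i}(c_i)}|Dv_n|.
\]
Then $\bar v_n=v_n$ on $\partial B_s$ and $\eps_nm_i\leq C\lambda_2+o(1)$. Poincar\'e's inequality gives
\begin{equation}\label{eq:moll}
|D\bar v_n|_i+\delta_i^{-1}\fint_{D_i}|\bar v_n-v_n|\leq Cm_i.
\end{equation}
Define $\bar u_n$ by \eqref{eq:blowup} with $\bar v_n+\varphi$ in place of $v_n$, and let $\zeta_n=\Theta(u_n,\bar u_n)+r_n^2\eps_n\psi(\xi)$. By \eqref{eq:cartan}, as forms in the variable $x=x_n+r_n\xi$,
\begin{equation}\label{eq:defect}
\bar u_n^*\theta-d\zeta_n=\Gamma(u_n,\bar u_n)-r_n\eps_n\,y(\varphi).
\end{equation}
We estimate $e_i=[\bar u_n^*\theta,\zeta_n]_i$, computed on the image cells, which have size $r_n\delta_i$.

Suppose first that $\dist(c_i,\partial B_s)<2\ell$. Then $\varphi=\psi=0$ on $D_i$. As $\Theta(u_n,\bar u_n)$ and $\Gamma(u_n,\bar u_n)$ are bounded by $C|\bar u_n-u_n|$, estimate \eqref{eq:moll} gives $e_i\leq O(r_n)+C\eps_nm_i$.

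There are finitely many other cells. On them $\bar v_n=v_n*\kappa_{\ell/100}$, which converges in $C^2$ to $w=v*\kappa_{\ell/100}$. Since $w+\varphi$ satisfies the two equations in (a), we have $|\bar u_n^*\theta|_i+|\bar u_n^*\omega|_i=o(\eps_n)$. Also $v_n\to v$ in $L^2$, so by (a) and \eqref{eq:defect},
\[
\frac{\zeta_n}{r_n\eps_n}\to\theta_0(w+\varphi-v)=0,\qquad\frac{\bar u_n^*\theta-d\zeta_n}{r_n\eps_n}\to y(w-v)
\]
in $L^1(D_i)$, as functions of $\xi$.

Combining the two cases, we obtain
\begin{multline}\label{eq:ellerror}
\limsup_{n\to\infty}\Big(\eps_n^{-2}\sum_i\delta_i^ke_i^2+\int_{B_s}|D\bar v_n-Dv|^2\Big)\\
\leq C\mu(Z_\ell)+C\int_{B_s}\big(\ell^{-2}|w-v|^2+|Dw-Dv|^2\big).
\end{multline}
The right-hand side tends to $0$ with $\ell$, because $\mu(\partial B_s)=0$, $v\in W^{1,2}$, and the mollifier is even. If $\lambda_2$ is small and $n$ is large, Proposition~\ref{prop:correct} applies to $\bar u_n$. It gives a horizontal graph $\tilde u_n=\bar u_n+\phi_n$ with the same boundary values, and $\int|D\phi_n|^2dx\leq Cr_n^k\sum_i\delta_i^ke_i^2$. Letting $\ell\to0$ slowly with $n$ finishes the proof.
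\end{proof}

\subsection{Excess decay estimate}

\begin{proposition}\label{prop:decay}
There are $\tau\in(0,1)$ and $\bar\eps>0$ such that every $\bar\eps$-sheet over $B_R(x)$ satisfies
\[
E(x,\tau R)\leq\max\{\tau E(x,R),\,R/\bar\eps\}.
\]
\end{proposition}

\begin{proof}
The value of $\tau\leq\frac1{80}$ is fixed at the end. If no $\bar\eps$ works, there are $\frac1n$-sheets $T_n$ over balls $B_{40r_n}(x_n)$ that violate the estimate. Put $\eps_n^2=E(x_n,40r_n)$. Then $\eps_n\to0$ and $r_n=o(\eps_n^2)$. We pass to subsequences freely.

\emph{Step 1: blow-up.} By Chebyshev's inequality, there is $b_n\in\spt T_n\cap\CC_{r_n}(x_n)$ at which the tangent plane $P_n$ is isotropic and within $C\eps_n$ of the optimal plane. Then $E(x_n,40r_n;P_n)\leq C\eps_n^2$ and $P_n\to P_0$. Write $P_n$ as the image of $A_n$, where $\pi A_n=\mathrm{id}$. By Lemma~\ref{lem:height}, $\spt T_n\cap\CC_{10r_n}(x_n)\subset\BB_{Cr_n}(b_n)$. Let $u_n$ and $K_n$ be given by Lemma~\ref{lem:lip} with $\lambda=\lambda_2$.

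For a rectifiable current $S$ put
\[
\mathcal E_n(S)=\eps_n^{-2}r_n^{-k}\int|\vec S-\vec P_n|^2\,d\|S\|.
\]
On graphs this reads $\mathcal E_n(\GG_u)=\eps_n^{-2}r_n^{-k}\int W_n(Du-A_n)\,dx$. For bounded $X$ the integrand satisfies
\begin{equation}\label{eq:W}
c|X|^2\leq W_n(X)\leq C|X|^2,\qquad W_n(X)=\big(1+O(|X|+|A_n-\iota|)\big)|X|^2.
\end{equation}
Use \eqref{eq:W} on $K_n$, and the Lipschitz and measure bounds off $K_n$. They show that the maps $v_n$ in \eqref{eq:blowup} satisfy $\|Dv_n\|_{L^2(B_2)}\leq C$, with $C$ independent of $\tau$. We are thus in the setting of Section~\ref{sec:comp}.

\emph{Step 2: comparison.} In $\CC_{2r_n}(x_n)$, the current $T_n-Q\GG_{u_n}$ has no boundary and has mass at most $C\eps_n^2r_n^k$. By slicing and Fatou's lemma, there is $s\in(1,2)$ with $\mu(\partial B_s)=0$ such that, along a subsequence,
\[
S_n=\partial\big((T_n-Q\GG_{u_n})\res\CC_{sr_n}(x_n)\big)
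\]
is a horizontal integral cycle of mass at most $C\eps_n^2r_n^{k-1}$. By Theorem~\ref{thm:C}, $S_n=\partial R_n$ with $R_n$ horizontal and $\M(R_n)\leq C\eps_n^{2k/(k-1)}r_n^k=o(\eps_n^2r_n^k)$.

Let $\varphi$ be admissible, and take $\tilde u_n$ from Lemma~\ref{lem:comp}. The currents
\[
T_n^s=T_n\res\CC_{sr_n}(x_n),\qquad\tilde T_n=Q\GG_{\tilde u_n}+R_n
\]
are horizontal and have the same boundary. Both lie in $\BB_{Cr_n}(b_n)$ and have mass at most $Cr_n^k$. For the constant metric $g_n=g(b_n)$, minimality therefore gives
\[
\M_{g_n}(T_n^s)\leq\M_{g_n}(\tilde T_n)+Cr_n^{k+1}.
\]
The constant $k$-form that is $g_n$-dual to the $g_n$-unit $k$-vector of $P_n$ takes the same value on both currents. Subtracting this value turns each mass into $\frac12\int|\vec S-\vec P_n|^2d\|S\|$, computed in the metric $g_n$. As $g_n$ tends to the Euclidean metric, this differs from the Euclidean expression by a factor $1+o(1)$. Using $r_n=o(\eps_n^2)$, Lemma~\ref{lem:comp} and \eqref{eq:W}, we conclude that
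\begin{equation}\label{eq:upper}
\limsup_{n\to\infty}\mathcal E_n(T_n^s)\leq\lim_{n\to\infty}\mathcal E_n(\tilde T_n)=Q\int_{B_s}|D(v+\varphi)|^2.
\end{equation}

Let $K_n'=\{\xi\in B_s:x_n+r_n\xi\in K_n,\ |Dv_n(\xi)|\leq\eps_n^{-1/2}\}$. Then $|B_s\setminus K_n'|\to0$, so $1_{K_n'}Dv_n\rightharpoonup Dv$ in $L^2(B_s)$. Let $T_n'$ be the part of $T_n^s$ that does not lie over $x_n+r_nK_n'$. By \eqref{eq:W},
\begin{equation}\label{eq:lower}
\mathcal E_n(T_n^s)=(Q+o(1))\int_{K_n'}|Dv_n|^2+\mathcal E_n(T_n').
\end{equation}
By \eqref{eq:upper}, \eqref{eq:lower} and lower semicontinuity, $\int_{B_s}|Dv|^2\leq\int_{B_s}|D(v+\varphi)|^2$ for every admissible $\varphi$. The choice $\varphi=0$ also gives
\begin{equation}\label{eq:strong}
1_{K_n'}Dv_n\to Dv\text{ in }L^2(B_s),\qquad\mathcal E_n(T_n')\to0.
\end{equation}

\emph{Step 3: the linear problem.} By Lemma~\ref{lem:comp}(a), $v$ takes values in $V_0$ and $y(v)=dz$ for some $z\in W^{2,2}(B_s,\R^p)$. Let $y^\dagger$ be the right inverse of $y|_{V_0}$ whose image is orthogonal to $V_0\cap\ker y$. Then $v=v'+y^\dagger(dz)$, where $v'$ takes values in $V_0\cap\ker y$.

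Test functions with values in $V_0\cap\ker y$ are admissible, so $v'$ is harmonic. The maps $y^\dagger(d\psi)$ are admissible as well, so
\[
\int_{B_s}D\big(y^\dagger(dz)\big)\cdot D\big(y^\dagger(d\psi)\big)=0\qquad\text{for }\psi\in C_c^\infty(B_s,\R^p).
\]
This fourth order system has constant coefficients. It is elliptic because $y^\dagger$ is injective. Interior estimates for $Dv'$ and $D^2z$ give $\sup_{B_{1/2}}(|Dv|+|D^2v|)\leq C\|Dv\|_{L^2(B_1)}\leq C$.

\emph{Step 4: conclusion.} Let $\hat P_n$ be the image of $A_n+\eps_nDv(0)$. Over $K_n'$ we have $|\vec T_n-\vec{\hat P}_n|\leq C\eps_n|Dv_n-Dv(0)|$. Elsewhere we use $|\vec T_n-\vec{\hat P}_n|\leq|\vec T_n-\vec P_n|+C\eps_n$, together with $\M(T_n')=o(r_n^k)$, which follows from \eqref{eq:mass}. By \eqref{eq:strong},
\[
\tau\leq\limsup_{n\to\infty}\eps_n^{-2}E(x_n,40\tau r_n;\hat P_n)\leq C\fint_{B_{40\tau}}|Dv-Dv(0)|^2\leq C_2\tau^2,
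\]
where $C_2$ does not depend on $\tau$. This is a contradiction for $\tau<1/C_2$.
\end{proof}

\subsection{Iteration and H\"older regularity}

\begin{proof}[Proof of Theorem~\ref{thm:epsreg}]
Note that $R\leq\eps_*$. Fix $x\in B_{R/2}$, and put $r_j=\tau^jR/2$ and $\kappa=\eps_*\max\{2^k,1/(\tau\bar\eps)\}$. We claim that $E(x,r_j)\leq\kappa\tau^j$ for all $j$.

This is clear for $j=0$. Suppose that it holds up to $j$. By \eqref{eq:tilt2} and a geometric series, the optimal plane at scale $r_j$ is within $C\sqrt{\eps_*}$ of $P_0$. By \eqref{eq:tilt1}, $E(x,r_j;P_0)\leq C\eps_*$, which is at most $\bar\eps$ for small $\eps_*$. Proposition~\ref{prop:decay} then gives the claim for $j+1$. Consequently
\begin{equation}\label{eq:camp}
E(x,r;P_0)\leq C\eps_*,\qquad E(x,r)\leq C\eps_*\,r/R\qquad\text{for }x\in B_{R/2},\ r\leq R/2.
\end{equation}
By the first bound and Lemma~\ref{lem:height}, $\spt T\cap\CC_{R/32}$ is the image of a graph $f$. As in Lemma~\ref{lem:lip}, $T=Q\GG_f$ there. By the second bound and Campanato's criterion, $\vec T\circ f$ is locally $C^{0,1/2}$, and hence so is $Df$.
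\end{proof}

\section{Higher regularity and proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:higher}

In the next two subsections, $f$ is a horizontal $C^{1,1/2}$ graph near $0$ with $f(0)=0$ and $Df(0)=\iota$. We assume that, on small balls and among nearby horizontal graphs with the same boundary values, it minimizes
\[
\mathcal A(f)=\int F(f,Df)\,dx,\qquad F(q,X)=\sqrt{\det(X^{\mathsf T}g(q)X)}.
\]
The linearization of the constraint at $f$ is
\[
\LL_f\phi=\frac d{dt}\Big|_{t=0}(f+t\phi)^*\theta=d(\theta_f(\phi))+\omega_f(\phi,Df\,\cdot).
\]
Both $\LL_f\phi$ and $d\LL_f\phi=\frac d{dt}\big|_{t=0}(f+t\phi)^*\omega$ are first order in $\phi$, with $C^{0,1/2}$ coefficients.

\subsection{Lagrange multipliers}

\begin{lemma}\label{lem:mult}
On some ball $B$ about $0$ there are an $\R^p$-valued function $\alpha$ and one-form $\sigma$, both of class $C^{1,1/2}$, such that $d^*\sigma=0$, $d\sigma(0)=0$, and
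\begin{equation}\label{eq:EL}
\mathcal A'(f)\varphi+\int_B\big(d\alpha\cdot\LL_f\varphi+d\sigma\cdot d\LL_f\varphi\big)=0\qquad\text{for }\varphi\in C_c^\infty(B,V).
\end{equation}
\end{lemma}

\begin{proof}
Use the cells of $(B_r,\partial B_r,r)$. Given a small $\lambda\leq\lambda_0/2$, choose $r$ so that $|f|_i+|Df-\iota|_i\leq\lambda$ for all $i$.

\emph{Step 1.} We show that $\mathcal A'(f)\phi=0$ whenever $\sup_i\|\phi\|_i<\infty$ and $\LL_f\phi=0$. Put $f_t=f+t\phi$ and $\zeta_t=\Theta(f,f_t)-t\theta_f(\phi)$. By \eqref{eq:cartan} and the equation for $\phi$,
\[
f_t^*\theta-d\zeta_t=\Gamma(f,f_t)-t\,\omega_f(\phi,Df\,\cdot).
\]
This form and $\zeta_t$ are $O(t^2\delta_i)$ on $D_i$. Taylor's formula gives $|f_t^*\theta|_i+|f_t^*\omega|_i=O(t^2)$, uniformly in $i$. Proposition~\ref{prop:correct} therefore yields a horizontal graph with the boundary values of $f$, at Lipschitz distance $O(t^2)$ from $f_t$. Minimality, for both signs of $t$, proves the assertion.

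\emph{Step 2.} Let $\varphi\in C_c^\infty(B_{r/2},V)$ and $\beta=\LL_f\varphi$. Put
\[
\mathcal N'\phi=\big(\LL_f\phi-\LL\phi,\ \theta_f(\phi)-\theta_0(\phi)\big).
\]
As in \eqref{eq:contract}, we have $[\mathcal N'\phi]_i\leq C\lambda\|\phi\|_i$, for both choices of norm in Lemma~\ref{lem:linear}. A Neumann series solves $\phi=\mathcal R((\beta,0)-\mathcal N'\phi)$ with $\sup_i\|\phi\|_i<\infty$, and then $\LL_f\phi=\beta$. The cells meeting $B_{r/2}$ have size comparable to $r$, so the $L^2$ version of the estimates gives $\|\phi\|_{W^{1,2}}\leq C_r(\|\beta\|_{L^2}+\|d\beta\|_{L^2})$. Step 1 applies to $\varphi-\phi$, whence
\[
|\mathcal A'(f)\varphi|=|\mathcal A'(f)\phi|\leq C_r\big(\|\LL_f\varphi\|_{L^2}+\|d\LL_f\varphi\|_{L^2}\big).
\]
By the Hahn--Banach theorem, \eqref{eq:EL} holds on $B_{r/2}$ with some $L^2$ forms $\mu_0,\mu_1$ in place of $d\alpha,d\sigma$.

\emph{Step 3.} Using Newtonian potentials of the zero extensions, decompose on $B_{r/2}$
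\[
\mu_0=d\alpha+d^*\gamma,\qquad\mu_1+\gamma=d\sigma+d^*\gamma',\qquad d^*\sigma=0,
\]
with $\alpha,\gamma,\sigma,\gamma'\in W^{1,2}$. As $\LL_f\varphi$ has compact support, integration by parts gives \eqref{eq:EL}.

Now insert $\varphi=L^\dagger(\alpha',\sigma')$ for test fields $(\alpha',\sigma')$, and add $\int d^*\sigma\cdot d^*\sigma'=0$. The result is a linear system for $(\alpha,\sigma)$ in divergence form, with $C^{0,1/2}$ coefficients and data. Its principal part at $0$ is
\[
d\alpha\cdot d\alpha'+d\sigma\cdot d\sigma'+d^*\sigma\cdot d^*\sigma',
\]
which is that of the Laplacian. Hence $\alpha$ and $\sigma$ are $C^{1,1/2}$ near $0$. Finally, subtract from $\sigma$ the linear one-form with antisymmetric coefficient matrix whose differential is $d\sigma(0)$. This preserves both \eqref{eq:EL} and $d^*\sigma=0$.
\end{proof}

\subsection{Smoothness}

\begin{proposition}\label{prop:smooth}
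The graph $f$ is smooth near $0$. It is real analytic there if $g$ and $\theta$ are.
\end{proposition}

\begin{proof}
By \eqref{eq:EL} and the equations $f^*\theta=0$, $f^*\omega=0$, $d^*\sigma=0$, the triple $(hf,\alpha,\sigma)$ is a $C^{1,1/2}$ critical point of the first order functional
\[
\int\Big(F(f,Df)+d\alpha\cdot f^*\theta+d\sigma\cdot f^*\omega-\tfrac12|d^*\sigma|^2\Big)\,dx.
\]
Since $d\sigma(0)=0$, the principal symbol of the linearized Euler--Lagrange system at $0$, in a unit direction $\xi$, pairs $(\nu,a,b)$ with $(\nu',a',b')$ as
\begin{multline*}
\nu\cdot\nu'+a\cdot\theta_0(\nu')+a'\cdot\theta_0(\nu)\\
+(\xi\wedge b)\cdot(\xi\wedge y(\nu'))+(\xi\wedge b')\cdot(\xi\wedge y(\nu))-b(\xi)\cdot b'(\xi).
\end{multline*}
Substitute $(\nu',a',b')=(\nu+\kappa L^\dagger(a,b),-a,-b)$. The expression becomes
\[
|\nu|^2+\kappa\,\nu\cdot L^\dagger(a,b)+\kappa|a|^2+\kappa|\xi\wedge b|^2+|b(\xi)|^2,
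\]
which is positive definite for small $\kappa>0$, uniformly in $\xi$. The substitution is invertible and does not depend on $\xi$. So, after a constant linear recombination of its equations, the system satisfies the Legendre--Hadamard condition along our solution near $0$. The regularity theory recalled in Section~\ref{sec:cited} applies.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take $T_*=T$, and let $R_n\to0$ be the radii of the blow-ups. Apply Lemma~\ref{lem:density} to $T\res\BB_{r_1}$ and the functions $|\cdot-q|$. Together with the convergence of the mass measures, it shows that $|hq|=o(R_n)$ uniformly for $q\in\spt T\cap\BB_{2R_n}$. Hence, for large $n$, the current
\[
T_n=T\res\{q:|\pi q|<R_n,\ |hq|<R_n\}
\]
has no boundary in $\CC_{R_n}$. By the constancy theorem and the convergence of the blow-ups, $\pi_\#T_n=Q\llbracket B_{R_n}\rrbracket$ for large $n$. Moreover
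\[
E(0,R_n;P_0)=2R_n^{-k}\big(\M(T_n)-Q|B_{R_n}|\big)\to0.
\]
By Theorem~\ref{thm:epsreg}, $T=Q\GG_f$ near $0$ for a horizontal $C^{1,1/2}$ graph $f$. Flatness gives $f(0)=0$ and $Df(0)=\iota$, and \eqref{eq:min} shows that $f$ minimizes $\mathcal A$. Proposition~\ref{prop:smooth} concludes the proof. For analytic data, the normal coordinates are analytic and $\theta$ can be chosen analytic near $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Outside $\spt\partial T$, almost every point is flat and its plane is isotropic and regular. Let $\mathcal U$ be the union of the neighborhoods in $\spt T$ provided by Theorem~\ref{thm:B}.

Let $O$ be an open set that meets $\spt T$ and is disjoint from $\spt\partial T$. Let $Q$ be the least multiplicity attained on a subset of $O$ of positive $\|T\|$-measure. Theorem~\ref{thm:B} applies at almost every point of that subset, so $\mathcal U$ meets $O$. If the multiplicity is constant, the theorem applies at almost every point outside $\spt\partial T$.
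\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:qc}]
For a quaternionic contact structure one can choose $\theta$ so that $\omega^a|_H=\langle I_a\cdot,\cdot\rangle$ for $a=1,2,3$. Here $\langle\cdot,\cdot\rangle$ is an inner product on $H$, and the $I_a$ are orthogonal complex structures satisfying the quaternion relations. If $P$ is isotropic, then $P\perp I_aP$ for each $a$. Given $w_1,w_2,w_3\in P$, the vector $\nu=-\sum_aI_aw_a$ therefore satisfies $\omega^a(\nu,\cdot)|_P=\langle w_a,\cdot\rangle$. So \eqref{eq:R} holds and Theorem~\ref{thm:A} applies.

In the quaternionic Heisenberg group, isotropic $k$-planes exist for $k\leq n$. A dilation makes any compactly supported horizontal cycle $S$ small enough for Theorem~\ref{thm:C}, so $S$ has a horizontal filling of finite mass. The condition $T\res\theta=0$ is preserved under weak convergence. The Federer--Fleming compactness theorem and the lower semicontinuity of mass then give a horizontal filling of least mass. Any such filling is a local minimizer, and the data are real analytic.
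\end{proof}

\end{document}
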